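\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Sp{{\mathbb S}}
\def\RP{{\mathbb{RP}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\eps{\varepsilon}

\begin{document}

\title{\bf Universality for Real and Complex Zeros of Random Polynomial Systems}
\author{Claude}
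\date{Autonomous unpublished manuscript}



\maketitle

\begin{abstract}
We prove universality theorems for the solutions of $d$ random polynomial equations in $d$ variables. The coefficients are independent and centered, and their distribution may be any law of variance one, discrete or not. In particular, the square root law of Kostlan, Shub and Smale holds asymptotically for all such laws: an elliptic system of large comparable degrees $n_1,\ldots,n_d$ has $(1+o(1))\sqrt{n_1\cdots n_d}$ real solutions, both on average and almost surely. We also find the expected number of real solutions for Kac systems and for systems spanned by orthogonal polynomials, and we show that the number of critical points of an elliptic polynomial is universal. These results follow from local universality of all correlation functions of real and complex common zeros, which we establish for general bases. The main tool is a probabilistic B\'ezout inequality for holomorphic maps, which takes the place of Jensen's formula in several variables.
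\end{abstract}

\section{Introduction}

By a theorem of Kac \cite{Kac}, a polynomial of degree $n$ with independent standard Gaussian coefficients has about $(2/\pi)\log n$ real zeros on average. Erd\H{o}s and Offord \cite{EO} obtained the same asymptotic for random signs, and Ibragimov and Maslova \cite{IM} for all centered i.i.d. coefficients of finite variance. Much of the later work has been guided by the principle of \emph{universality}: the zeros should depend on the basis, but not on the law of the coefficients. In one variable this principle is well established. For the global distribution of complex zeros in general bases we refer to Pritsker \cite{Pr}, which was the starting point of the present paper, and to Dauvergne \cite{Da}. For local correlations and real zeros, see Tao and Vu \cite{TV}, Nguyen and Vu \cite{NV}, Flasche and Kabluchko \cite{FK}, and Do, Nguyen and Vu \cite{DNV}.

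The basic model in several variables is the \emph{elliptic}, or Kostlan--Shub--Smale, system
\begin{align} \label{1.1}
P_i(X)=\sum_{|\alpha|=n_i} A_{i,\alpha}\binom{n_i}{\alpha}^{1/2}X^\alpha=0,\qquad i=1,\ldots,d,
\end{align}
where $X=(X_0,\ldots,X_d)$ and $\binom{n_i}{\alpha}$ is the multinomial coefficient. If the $A_{i,\alpha}$ are independent standard real Gaussian variables, then the expected number of solutions in $\RP^d$ is $\sqrt{n_1\cdots n_d}$, the square root of the B\'ezout number. This is due to Kostlan \cite{Ko} and to Shub and Smale \cite{SS}. Gaussian systems are now understood in considerable detail. Edelman and Kostlan \cite{EK} gave integral formulas for general bases, Bleher, Shiffman and Zelditch \cite{BSZ} found the scaling limits of correlations between complex zeros, and limit theorems for the number of real solutions are proved in \cite{AADL} and \cite{AGLS}.

Far less is known for other laws. The closest earlier work is that of Bleher and Di \cite{BD}. They proved local universality for elliptic polynomials in one variable, and indicated an extension to \eqref{1.1}. Their method is the Kac--Rice formula, and it requires decay of the characteristic function of the coefficients, which excludes discrete laws. For Kac systems with random signs, Kozma and Zeitouni \cite{KZ} showed that $d+1$ equations in $d$ variables typically have no solution, and Bayraktar and \c{C}elik \cite{BC} proved global equidistribution of the complex solutions of $d$ equations. There are also universality results for one equation in several variables, see, e.g., Angst, Pham and Poly \cite{APP}. To our knowledge, the asymptotic number of real solutions was not known for any of the classical systems with $d\ge2$ and random signs.

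We solve this problem for all laws of finite variance. If $N_n$ is the number of real solutions of \eqref{1.1}, and the degrees tend to infinity at comparable rates, then
\[
\frac{N_n}{\sqrt{n_1\cdots n_d}}\longrightarrow 1\quad\mbox{almost surely and in every } L^p,\ p<\infty.
\]
We also extend to systems the logarithmic law of Kac, Erd\H{o}s--Offord and Ibragimov--Maslova, and the $1/\sqrt3$ law for random orthogonal polynomials of Lubinsky, Pritsker and Xie \cite{LPX}.

The difficulty is to control the expected number of zeros in a small ball. Convergence in distribution at the local scale comes from the central limit theorem, as in \cite{IKM}, but it says nothing about rare events with many zeros. In one variable these are handled by Jensen's formula, which bounds the number of zeros by the growth of the function. Cornalba and Shiffman \cite{CS} showed that no such bound holds for holomorphic maps when $d\ge2$. We prove that a bound does hold with very high probability. The Taylor polynomials of maps with a zero of multiplicity at least $m$ form an algebraic set whose codimension tends to infinity with $m$. An inequality of Littlewood--Offord type shows that the Taylor polynomials of a random map stay away from this set at all points simultaneously. This confines the zeros to small islands, where they can be counted by the theorems of Rouch\'e and B\'ezout. The argument does not use independence of the equations, so it also applies to critical points.

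The dimension $d$ is fixed throughout. We do not discuss rates of convergence to the Gaussian limits or fluctuations.

Section 2 contains the B\'ezout inequality and the local universality theorem. The results on the number of real solutions are stated in Section 3. Section 4 contains the proofs.

\section{Local Universality of Common Zeros}

We write $\B_\rho$ for the open ball of radius $\rho$ about the origin in $\C^d$, $z\cdot w=\sum z_kw_k$, and $\|g\|_S=\sup_S|g|$. All random coefficients in this paper satisfy the following condition.

\textbf{Assumption 1} The coefficients $A_j$ are independent complex random variables with $\E[A_j]=0$ and $\E[|A_j|^2]=1$. Their laws belong to a fixed family $\cL$ such that
\[
\lim_{b\to\infty}\ \sup_{\nu\in\cL}\ \int_{|z|>b}|z|^2\,d\nu(z)=0.
\]

For identically distributed coefficients the last condition is automatic. Constants may depend on $d$ and $\cL$ without further mention. In a sequence of polynomials or systems, the coefficients of different members may depend on each other in any way.

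Consider a finite sum
\[
g(z)=\sum_j A_j\phi_j(z),
\]
where $\phi_j:\Omega\to\C^r$ are nonrandom holomorphic maps on an open set $\Omega\subset\C^d$. We study the zeros of the map $\cD g:\Omega\to\C^d$ in two cases:
\[
r=d,\quad \cD g=g\quad\mbox{(systems)},\qquad\qquad r=1,\quad \cD g=\nabla g\quad\mbox{(critical points)}.
\]
A system of independent equations is obtained when each $\phi_j$ has only one nonzero component.

Let $\cP_m$ be the space of polynomial maps $\C^d\to\C^r$ of degree at most $m$, with the Euclidean norm of the coefficients. The \emph{jet} $J^m_zg\in\cP_m$ is the Taylor polynomial of $u\mapsto g(z+u)$. Its covariance matrix is
\[
Q_m(z)=\E\left[(J_z^mg)(J_z^mg)^*\right].
\]
The entries of $Q_m$ are, up to factorials, derivatives of the kernel $\E[g(z)g(w)^*]$ on the diagonal. We say that $g$, defined on $\B_4$, is \emph{$(m,\lambda)$-regular} if
\[
\sum_j|\phi_j(z)|^2\le 1/\lambda\ \mbox{ on }\B_4\qquad\mbox{and}\qquad Q_m(z)\ge\lambda I\ \mbox{ on }\overline{\B}_1.
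\]

\begin{theorem} \label{thm2.1}
For every $q\ge1$ there is an integer $m$ such that for every $\lambda>0$ there is a constant $B$ with the following property. If $g$ is $(m,\lambda)$-regular and
\[
\max_j\|\phi_j\|_{\B_4}\le\delta\le 1/B,
\]
then, with probability at least $1-\delta^q$, every holomorphic map $H:\B_2\to\C^d$ satisfying $\|H-\cD g\|_{\B_2}\le\delta^B$ has at most $B\log^d(1/\delta)$ zeros in $\overline{\B}_1$, counted with multiplicity.
\end{theorem}

For polynomials of degree $n$, one can usually take $\delta=n^{-c}$ after rescaling. Since $q$ is arbitrary, the exceptional probability is then smaller than any power of $n$, and the classical B\'ezout bound suffices on the exceptional event. For Gaussian fields, nondegeneracy of jets was shown to imply finiteness of moments of the number of zeros and critical points by Gass and Stecconi \cite{GS}, using the Kac--Rice formula.

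We now consider a sequence $g_n=\sum_jA_{j,n}\phi_{j,n}$ on a fixed open set $\Omega$.

\textbf{Assumption 2} The kernels $\E[g_n(z)g_n(w)^*]$ and $\E[g_n(z)g_n(w)^T]$ converge locally uniformly to those of a centered Gaussian holomorphic map $g$. The matrices $Q_m(z)$ of $g$ are positive definite for all $m$ and all $z\in\Omega$.

\textbf{Assumption 3} There are $\delta_n\to0$ and $C_0>0$ such that $\max_j\|\phi_{j,n}\|_\Omega\le\delta_n$, and $\cD g_n$ never has more than $\delta_n^{-C_0}$ isolated zeros in $\Omega$, counted with multiplicity.

A system with discrete coefficients may have infinitely many solutions with positive probability. We therefore count \emph{isolated} zeros, by which we always mean zeros that are isolated among the complex ones. For a holomorphic map $F:\Omega\to\C^d$, let $\tau_F$ be the counting measure of its isolated zeros with multiplicities, and let $\tau_F^{\R}$ be the counting measure of its distinct isolated zeros in $\R^d$. We call $F$ \emph{real} if $\Omega$ is invariant under conjugation and $F(\bar z)=\overline{F(z)}$. Spaces of measures carry the vague topology.

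\begin{theorem} \label{thm2.2}
Suppose that Assumptions 1--3 hold, and set $F_n=\cD g_n$, $F=\cD g$.\\
\textup{(i)} Almost surely, all zeros of $F$ are isolated. The measures $\tau_{F_n}$ converge to $\tau_F$ in distribution, and
\begin{align} \label{2.1}
\sup_n\E\left[\tau_{F_n}(S)^p\right]<\infty
\end{align}
for all compact sets $S\subset\Omega$ and all $p\ge1$.\\
\textup{(ii)} If the maps $g_n$ are real, then $(\tau_{F_n},\tau^{\R}_{F_n})$ converges to $(\tau_F,\tau_F^{\R})$ in distribution, and
\begin{align} \label{2.2}
\lim_{n\to\infty}\E\left[\tau_{F_n}^{\R}(S)\right]=\E\left[\tau_F^{\R}(S)\right]
\end{align}
for every relatively compact Borel subset $S$ of $\Omega\cap\R^d$ whose boundary has measure zero.\\
\textup{(iii)} These conclusions persist if $F_n$ is replaced by random holomorphic maps $\tilde F_n$, real in case \textup{(ii)}, that have at most $\delta_n^{-C_0}$ isolated zeros and satisfy $\P(\|\tilde F_n-F_n\|_\Omega>\delta_n^q)=O(\delta_n^q)$ for every $q$.
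\end{theorem}

By \eqref{2.1}, all joint moments of integrals of compactly supported continuous functions against these measures converge. Thus the real, complex and mixed correlation functions of all orders converge, as measures, to the Gaussian ones. The next corollary shows that the scaling limit of \cite{BSZ} is universal in the coefficients. For a unit vector $x\in\C^{d+1}$ and an orthonormal basis $e_1,\ldots,e_d$ of $x^\perp$, put
\begin{align} \label{2.3}
X_x(u)=x+n^{-1/2}(u_1e_1+\cdots+u_de_d).
\end{align}
Whenever we deal with \eqref{1.1}, the degrees depend on a parameter $n$, and
\begin{align} \label{2.4}
\lim_{n\to\infty}n_i/n=t_i\in(0,\infty).
\end{align}

\begin{corollary} \label{cor2.3}
Let $P=(P_1,\ldots,P_d)$ be given by \eqref{1.1}, and suppose that $x$ is not on a coordinate axis. If $\E[A_{i,\alpha}^2]=0$ for all $i,\alpha$, then Theorem \ref{thm2.2}\,\textup{(i)} holds on $\C^d$ for $F_n(u)=P(X_x(u))$ and the map $F$ with components
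\[
\sum_{\beta}\xi_{i,\beta}\,\frac{(\sqrt{t_i}\,u)^\beta}{\sqrt{\beta!}},\qquad i=1,\ldots,d,
\]
where $\xi_{i,\beta}$ are independent standard complex Gaussian variables. If instead the coefficients and the vectors $x,e_1,\ldots,e_d$ are real, then \textup{(i)} and \textup{(ii)} hold with standard real Gaussian $\xi_{i,\beta}$.
\end{corollary}

The coordinate axes must be excluded, because the value of $P_i$ there is a multiple of a single coefficient.

\section{Number of Real Zeros of Random Systems}

In this section the coefficients are real and satisfy Assumption 1. Let $\Sp^d$ be the unit sphere of $\R^{d+1}$, and let
\[
\gamma_d=\pi^{-(d+1)/2}\,\Gamma\left(\frac{d+1}{2}\right)=\frac{2}{\vol(\Sp^d)}.
\]
We begin with the square root law.

\begin{theorem} \label{thm3.1}
Let $N_n$ be the number of isolated solutions of \eqref{1.1} in $\RP^d$, where the degrees satisfy \eqref{2.4}. For all $\eps>0$ and $q>0$,
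\begin{align} \label{3.1}
\P\left(\left|\frac{N_n}{\sqrt{n_1\cdots n_d}}-1\right|>\eps\right)=O(n^{-q})\quad\mbox{as }n\to\infty.
\end{align}
The probability that some real solution is not isolated is also $O(n^{-q})$. Consequently, $N_n/\sqrt{n_1\cdots n_d}\to1$ almost surely and in $L^p$ for every $p<\infty$, and
\[
\E[N_n]=(1+o(1))\sqrt{n_1\cdots n_d}.
\]
\end{theorem}

Since the coefficients need not have identical distributions, the case of fewer equations follows as well.

\begin{corollary} \label{cor3.2}
Let $1\le k<d$. Let $V_n$ be the $(d-k)$-dimensional volume of the set of points of $\RP^d$ at which the complex variety $P_1=\cdots=P_k=0$ has local dimension $d-k$. Then
\[
\frac{V_n}{\sqrt{n_1\cdots n_k}}\longrightarrow\vol(\RP^{d-k})\quad\mbox{almost surely and in every }L^p,\ p<\infty.
\]
\end{corollary}

The equations for the critical points of a polynomial all involve the same coefficients. Nevertheless, the number of their solutions is also universal. Here a critical point is called isolated if it is isolated among the critical points on the complex quadric $X\cdot X=1$.

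\begin{theorem} \label{thm3.3}
Let $P$ be a single elliptic polynomial of degree $n$ as in \eqref{1.1}, and let $N_n$ be the number of isolated critical points of its restriction to $\Sp^d$. Set
\[
c_d=\vol(\Sp^d)\,(2\pi)^{-d/2}\,\E[|\det H|],
\]
where $H$ is the centered symmetric Gaussian $d\times d$ matrix with $\E[H_{ij}H_{kl}]=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. Then all conclusions of Theorem \ref{thm3.1} hold with $c_d\,n^{d/2}$ in place of $\sqrt{n_1\cdots n_d}$.
\end{theorem}

We turn to the two ensembles whose univariate versions are studied in \cite{Pr}. The first is spanned by monomials.

\begin{theorem} \label{thm3.4}
Let $N_n$ be the number of isolated solutions in $\R^d$ of the Kac system
\[
P_i(z)=\sum_{|\alpha|\le n}A_{i,\alpha}z^\alpha=0,\qquad i=1,\ldots,d.
\]
Then
\[
\E[N_n]=\big((d+1)\gamma_d+o(1)\big)\log^d n\quad\mbox{as }n\to\infty.
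\]
\end{theorem}

For $d=1$ the constant is $2/\pi$. For $d=2$, the theorem says that two plane curves of degree $n$ with random coefficients $\pm1$ have about $\frac{3}{2\pi}\log^2n$ real intersection points on average.

The second ensemble is spanned by orthogonal polynomials. Let $E\subset\R$ be a finite union of nondegenerate compact intervals, with equilibrium measure $\mu_E$, and let $E_0$ be obtained from the interior of $E$ by removing finitely many points. Let $w$ be an integrable weight on $E$ that is positive and continuous on $E_0$, and let $p_k$ be its orthonormal polynomials. We assume that for every compact set $J\subset E_0$ there is $c\in(0,1/2]$ such that
\begin{align} \label{3.2}
\|p_k\|_J=O(k^{1/2-c})\quad\mbox{as }k\to\infty.
\end{align}
All Jacobi polynomials satisfy this condition with $c=1/2$.

\begin{theorem} \label{thm3.5}
Suppose that \eqref{3.2} holds. Let $N_n(S)$ be the number of isolated solutions in $S\subset\R^d$ of the system
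\[
P_i(z)=\sum_{\alpha\in\{0,\ldots,n\}^d}A_{i,\alpha}\,p_{\alpha_1}(z_1)\cdots p_{\alpha_d}(z_d)=0,\qquad i=1,\ldots,d.
\]
For every product of intervals $S$, including $S=\R^d$, we have
\begin{align} \label{3.3}
\lim_{n\to\infty}\frac{\E[N_n(S)]}{n^d}=\gamma_d\left(\frac{\pi}{\sqrt3}\right)^d\mu_E^{\otimes d}(S).
\end{align}
\end{theorem}

For $d=1$ the constant is $1/\sqrt3$. That case is treated, under different conditions on the weight, in \cite{LPX} for Gaussian coefficients and in \cite{DNV} for coefficients with $2+\eps$ moments.

Some condition on the tails is needed for the results of this section. Even for $d=1$, the constant in Theorem \ref{thm3.4} changes for symmetric stable coefficients of infinite variance, see Logan and Shepp \cite{LS}.

\section{Proofs}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Proofs for Section 2}

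We start with three deterministic lemmas. The first is a version of the count of zeros in islands due to Buhovsky, I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c \cite{BPPSS}. We include the proof because the dependence on $\theta$ is needed later.

\begin{lemma} \label{lem4.1}
Let $U\subset\C^d$ be an open ball or polydisk centered at $0$, let $S\subset U$, $0<\theta<1$, and $0<\eta\le M$. Suppose that $F:U\to\C^d$ is holomorphic, $\|F\|_U\le M$, and every component of $\{z\in U:|F(z)|<\eta\}$ that meets $S$ is contained in $\theta U$. If $H$ is holomorphic and $\|H-F\|_U\le\eta/2$, then the zeros of $H$ in $S$ are isolated, and their number with multiplicities is at most $D^d$, where
\[
D=\left\lceil\frac{1}{1-\theta}\log\frac{2M}{\eta(1-\theta)}\right\rceil.
\]
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $F$ of degree $D$. Cauchy's estimates on complex lines through $0$ give $\|F-P\|_{\theta U}\le M\theta^{D+1}/(1-\theta)\le\eta/2$. Each zero of $H$ in $S$ lies in one of the components $W$ from the statement. Such a component is relatively compact in $U$, and $|F|=\eta$ on $\partial W$. By Rouch\'e's theorem for holomorphic maps \cite{Ch}, $H$ and $P$ have the same finite number of zeros in $W$ as $F$. By B\'ezout's inequality \cite{Fu}, $P$ has at most $D^d$ isolated zeros.
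\end{proof}

Let $\cO$ be the ring of holomorphic germs at $0\in\C^d$, with maximal ideal $\fm$. For a germ $F$ with values in $\C^d$, let $(F)$ be the ideal generated by its components, and let $\mult F=\dim\cO/(F)\in\{0,1,\ldots,\infty\}$. For $m\ge1$, define
\[
\Sigma_m=\{P\in\cP_m:\ \mult\cD P\ge m\}.
\]
This set is invariant under $P(u)\mapsto aP(bu)$ for $a,b\ne0$. The next lemma is a form of Tougeron's theorem that germs of infinite multiplicity have infinite codimension \cite{Tou}.

\begin{lemma} \label{lem4.2}
The set $\Sigma_m$ is algebraic, and its codimension in $\cP_m$ tends to infinity with $m$. If $P\in\cP_m\setminus\Sigma_m$, then $\fm^{m-1}\subset(\cD P)$.
\end{lemma}

\begin{proof}
For an ideal $I\subset\cO$, the numbers $c_k=\dim\cO/(I+\fm^k)$ are nondecreasing, and $c_0=0$. If $c_m<m$, then $c_k=c_{k+1}$ for some $k<m$, so that $\fm^k\subset I$ by Nakayama's lemma. In that case $\fm^{m-1}\subset I$ and $\dim\cO/I=c_m$. This proves the last assertion, and shows that $\dim\cO/I\ge m$ if and only if $c_m\ge m$. For $I=(\cD g)$, the number $c_m$ is the dimension of the cokernel of
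\[
(\cO/\fm^m)^d\to\cO/\fm^m,\qquad a\mapsto a\cdot\cD g.
\]
This map depends linearly on $J_0^mg$. Hence $\Sigma_m$ is algebraic, and $\Sigma_{m'}\subset\pi^{-1}(\Sigma_m)$ for $m'>m$, where $\pi:\cP_{m'}\to\cP_m$ is the truncation. In particular, the codimension is nondecreasing.

Let $m'=(m+1)^d+1$. Given $P\in\cP_m$, put $\tilde P=P+(u_1^{m+1},\ldots,u_d^{m+1})$ in the case of systems, and $\tilde P=P+\sum_ku_k^{m+1}$ in the case of critical points. The leading forms of the components of $\cD\tilde P$ vanish simultaneously only at $0$. By B\'ezout's theorem, $\mult\cD\tilde P\le(m+1)^d$, so $\tilde P\notin\Sigma_{m'}$. Thus, for each irreducible component $V$ of $\Sigma_m$, the set $\Sigma_{m'}\cap\pi^{-1}(V)$ is a proper subvariety of the irreducible variety $\pi^{-1}(V)$. It follows that $\Sigma_{m'}$ has strictly larger codimension than $\Sigma_m$.
\end{proof}

Lower bounds of the following kind, in a more explicit form, appear in the theory of multiplicity operators of Binyamini and Novikov \cite{BN}.

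\begin{lemma} \label{lem4.3}
For every $m\ge1$ there are $c,L>0$ such that, for every holomorphic $G:\B_1\to\C^r$ with $\|G\|_{\B_1}\le1$, there is $\rho\in[0,1/2]$ with
\[
\min_{|u|=\rho}|\cD G(u)|\ge c\,\dist(J_0^mG,\Sigma_m)^L.
\]
\end{lemma}

\begin{proof}
By Cauchy's estimates, there is $C_m$ such that $P=J_0^mG$ has norm at most $C_m$ and $|\cD G(u)-\cD P(u)|\le C_m|u|^m$ for $|u|\le1/2$. The function
\[
\psi(P)=\max_{0\le\rho\le1/2}\Big(\min_{|u|=\rho}|\cD P(u)|-C_m\rho^m\Big)
\]
is nonnegative, continuous and semialgebraic on $\cP_m$. If $P\notin\Sigma_m$, then Lemma \ref{lem4.2} gives $|\cD P(u)|\ge c_P|u|^{m-1}$ near $0$, so $\psi(P)>0$. The {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} now gives $\psi(P)\ge c\dist(P,\Sigma_m)^L$ on the closed ball of radius $C_m$ in $\cP_m$.
\end{proof}

The probabilistic ingredient is a small ball estimate for neighborhoods of complex varieties. Related Littlewood--Offord problems for exact membership in a set are studied in \cite{FKS}. Our estimate involves only the Hermitian covariance, so it is uniform over real and complex points. We use the following classical inequality \cite{Es}.

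\medskip
\noindent\textbf{Esseen's Inequality} \textit{For a random vector $Y$ in $\R^N$ and $\rho>0$,}
\[
\sup_y\P(|Y-y|\le\rho)\le C_N\,\rho^N\int_{|t|\le1/\rho}\left|\E\left[e^{i\langle t,Y\rangle}\right]\right|dt.
\]

\begin{lemma} \label{lem4.4}
Let $v_j\in\C^M$ satisfy $\lambda I\le\sum_jv_jv_j^*\le\lambda^{-1}I$ and $|v_j|\le\delta/\lambda$. Let $V\subset\C^M$ be an irreducible algebraic variety of codimension $\kappa\ge1$. Then
\[
\P\Big(\dist\Big(\sum_jA_jv_j,V\Big)\le\delta\Big)\le C\delta^{\kappa-1},
\]
where $C$ depends only on $M$, $\lambda$, $\deg V$ and $\cL$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. We first reduce to random signs. Let $A_j'$ be independent copies of $A_j$, let $\epsilon_j$ be independent uniform signs, and put $\zeta_j=(A_j-A_j')/2$. The variables $(A_j+A_j')/2+\epsilon_j\zeta_j$ have the same joint law as the $A_j$. Since $\E[|\zeta_j|^2]=1/2$ and $|\zeta_j|\le\max(|A_j|,|A_j'|)$, Assumption 1 provides $b$ such that $\E[|\zeta_j|^2\mathbf 1_{|\zeta_j|\le b}]\ge1/4$ for all $j$. Set
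\[
w_j=\zeta_j\mathbf 1_{|\zeta_j|\le b}\,v_j,\qquad W=\sum_jw_jw_j^*.
\]
Then $(\lambda/4)I\le\E[W]\le\lambda^{-1}I$. As $\sum_j|v_j|^4\le C\delta^2$, Hoeffding's inequality applied to the entries shows that $\|W-\E[W]\|\le\lambda/8$ outside an event of probability $Ce^{-c/\delta^2}$. We condition on values of $A_j,A_j'$ outside this event, and on the signs $\epsilon_j$ with $|\zeta_j|>b$. Our sum becomes a constant vector plus $\sum_j\epsilon_jw_j$.

Subtract this constant vector and apply $W^{-1/2}$. By the Autonne--Takagi factorization, a further unitary map makes the complex symmetric matrix $\sum_jw_jw_j^T$ diagonal with nonnegative entries. These maps preserve the dimension and degree of $V$, and distort distances by a bounded factor. After multiplying $\delta$ by a constant, it remains to bound $\P(\dist(Y,V)\le\delta)$, where
\[
Y=\sum_j\epsilon_jw_j,\qquad|w_j|\le\delta,\qquad\E[YY^*]=I,\qquad\E[YY^T]=\operatorname{diag}(\sigma_1,\ldots,\sigma_M),\quad\sigma_l\ge0.
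\]
The $2M$ real coordinates of $Y$ are uncorrelated. The variance of $\Re Y_l$ is $(1+\sigma_l)/2\in[1/2,1]$, and that of $\Im Y_l$ is $s_l^2=(1-\sigma_l)/2$. Put $\rho_l=\max(s_l,\delta)$. Since $|\cos x|\le e^{-x^2/2}$ for $|x|\le1$, Esseen's inequality gives
\begin{align} \label{4.1}
\sup_y\P(|Y-y|\le3\delta)\le C\prod_{l=1}^M\frac{\delta^2}{\rho_l}.
\end{align}

Let $R=\log(1/\delta)$. By Hoeffding's inequality, $Y$ lies in the box
\[
\Pi=\{y\in\C^M:\ |\Re y_l|\le R,\ |\Im y_l|\le R\rho_l\ \mbox{ for all }l\}
\]
outside an event of probability $4Me^{-R^2/2}$. Choose a maximal $2\delta$-separated subset $S$ of $V\cap2\Pi$. If $Y\in\Pi$ and $\dist(Y,V)\le\delta$, then $\dist(Y,S)\le3\delta$.

Let $k=M-\kappa$ be the dimension of $V$. The open balls of radius $\delta$ about the points of $S$ are disjoint and lie in $3\Pi$. By Lelong's lower bound, each of them meets $V$ in a set of $2k$-dimensional volume at least $c\delta^{2k}$. By Wirtinger's formula, the volume of $V\cap3\Pi$ is the sum of the volumes of its projections to the coordinate $k$-planes, counted with multiplicity; see \cite{Ch} for both facts. The multiplicity is at most $\deg V$ almost everywhere. Therefore
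\[
\#S\le C\delta^{-2k}\deg V\sum_{|I|=k}\ \prod_{l\in I}36R^2\rho_l\le CR^{2k}\sum_{|I|=k}\ \prod_{l\in I}\frac{\rho_l}{\delta^2},
\]
where $I$ runs over subsets of $\{1,\ldots,M\}$. Together with \eqref{4.1} and $\rho_l\ge\delta$, this yields
\[
\P(\dist(Y,S)\le3\delta)\le CR^{2k}\sum_{|I|=k}\ \prod_{l\notin I}\frac{\delta^2}{\rho_l}\le CR^{2k}\delta^\kappa\le C\delta^{\kappa-1}.
\]
The two discarded events have probabilities smaller than any power of $\delta$.
\end{proof}

We say that $F$ has an \emph{$\eta$-barrier} at $z$ if $|F|\ge\eta$ on some sphere centered at $z$ with radius in $[0,1/4]$. In this case, every connected subset of $\{|F|<\eta\}$ that contains $z$ lies in $z+\B_{1/4}$. The following lemma is the key step. The factor $e^h$, which acts componentwise, will be needed only for elliptic polynomials near the coordinate axes.

\begin{lemma} \label{lem4.5}
For every $q\ge1$ there is $m$ such that for every $\lambda>0$ there is $B$ with the following property. Suppose that $g$ is $(m,\lambda)$-regular and $\max_j\|\phi_j\|_{\B_4}\le\delta\le1/B$. Let $h:\B_4\to\C^r$ be a nonrandom holomorphic map with $\|h\|=\|h\|_{\B_4}\le\delta^{-q}$. Then, with probability at least $1-\delta^q$, we have $\|g\|_{\B_3}\le\delta^{-q}$, and $\cD(e^hg)$ has a $\delta^Be^{-\|h\|}$-barrier at every point of $\overline{\B}_1$.
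\end{lemma}

\begin{proof}
By Lemma \ref{lem4.2}, we can choose $m$ so that $\Sigma_m$ has codimension $\kappa\ge4d(q+1)+q+2$. Put $R=\delta^{-q}$ and $J_z=J_z^m$. The mean value inequality gives
\begin{align} \label{4.2}
\E\left[\|g\|_{\B_3}^2\right]\le C\int_{\B_4}\sum_j|\phi_j|^2\le C,
\end{align}
so that $\P(\|g\|_{\B_3}>R)\le C\delta^{2q}$.

For $z\in\overline{\B}_1$, let $L_z$ be the automorphism of $\cP_m$ given by multiplication by $e^{h(z+u)-h(z)}$, followed by truncation. Cauchy's estimates for $h$ show that, for $z,w\in\overline{\B}_1$ with $|z-w|\le1/R$,
\begin{align} \label{4.3}
\|L_z^{-1}\|\le CR^m\qquad\mbox{and}\qquad\|L_z^{-1}L_w-I\|\le CR|z-w|.
\end{align}
Take a $\delta^2R^{-2}$-net in $\overline{\B}_1$ with at most $C\delta^{-4d(q+1)}$ points. At each point $z$ of the net, apply Lemma \ref{lem4.4} to the vectors $J_z\phi_j$ and to the irreducible components of $L_z^{-1}\Sigma_m$. Its hypotheses hold, with a smaller $\lambda$, by regularity and Cauchy's estimates. The number, dimensions and degrees of the components do not depend on $z$ or $h$. Hence, outside an event of probability $C\delta^{q+1}+C\delta^{2q}\le\delta^q$, we have $\|g\|_{\B_3}\le R$ and
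\[
\dist(J_zg,L_z^{-1}\Sigma_m)>\delta\quad\mbox{for all }z\mbox{ in the net}.
\]

Assume that these inequalities hold. Let $w\in\overline{\B}_1$, and let $z$ be a nearest point of the net. By \eqref{4.3} and Cauchy's estimates for $g$,
\[
|L_z^{-1}L_wJ_wg-J_zg|\le CR^2|z-w|\le C\delta^2\le\delta/2.
\]
It follows that $\dist(L_wJ_wg,\Sigma_m)\ge c\delta R^{-m}$. For a small constant $c_1\in(0,1)$, the map
\[
G(u)=c_1R^{-1}e^{h(w+u/R)-h(w)}g(w+u/R)
\]
is bounded by $1$ on $\B_1$. Its jet at $0$ is obtained from $L_wJ_wg$ by the substitution $P(u)\mapsto c_1R^{-1}P(u/R)$, which preserves $\Sigma_m$. Thus $\dist(J_0G,\Sigma_m)\ge c\delta R^{-2m-1}$. By Lemma \ref{lem4.3}, $|\cD G|\ge\delta^B$ on a sphere of radius at most $1/2$ about $0$, provided $B$ is large. Since $|\cD G(u)|\le e^{\|h\|}|\cD(e^hg)(w+u/R)|$ and $R\ge2$, this is the required barrier at $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
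Apply Lemma \ref{lem4.5} with $h=0$. On the resulting event $\|\cD g\|_{\B_2}\le C\delta^{-q}$, and each component of $\{|\cD g|<\delta^B\}$ that meets $\overline{\B}_1$ lies in $\B_{3/2}$. Now use Lemma \ref{lem4.1} with $U=\B_2$, $S=\overline{\B}_1$ and $\theta=3/4$, and increase $B$.
\end{proof}

We record how Theorem \ref{thm2.1} gives moment bounds. Suppose that $Z\ge0$, $\delta_0\le1/B$, and $\P(Z>B\log^d(1/\delta))\le C\delta^q$ for all $\delta\in[\delta_0,1/B]$. The tail of $\min(Z,B\log^d(1/\delta_0))$ at $t$ is then at most $C\exp(-ct^{1/d})$. Applying the Cauchy--Schwarz inequality on the event $Z>B\log^d(1/\delta_0)$, we obtain
\begin{align} \label{4.4}
\E[Z^p]\le C_p\left(1+\delta_0^{q/2}\,\E[Z^{2p}]^{1/2}\right),
\end{align}
with $C_p$ independent of $\delta_0$.

\begin{proof}[Proof of Theorem \ref{thm2.2}]
We work with $\tilde F_n$, which includes the case $\tilde F_n=F_n$. A compact subset of $\Omega$ is covered by finitely many balls $a+\rho\overline{\B}_1$ with $a+\rho\overline{\B}_4\subset\Omega$. To prove \eqref{2.1}, we may therefore rescale and assume that $S=\overline{\B}_1$ and $\overline{\B}_4\subset\Omega$. By Assumption 2, for every $m$ there is $\lambda>0$ such that $g_n$ is $(m,\lambda)$-regular for all large $n$. Theorem \ref{thm2.1} and the hypothesis of (iii) show that \eqref{4.4} applies to $Z=\tau_{\tilde F_n}(S)$, with $\delta_0=\delta_n$ and any $q$. Since $Z\le\delta_n^{-C_0}$, any choice $q\ge2pC_0$ gives \eqref{2.1}.

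Assumption 1 and $\delta_n\to0$ imply Lindeberg's condition for the values of $g_n$ at finitely many points. Estimate \eqref{4.2} and Montel's theorem give tightness for locally uniform convergence. Hence $F_n$ and $\tilde F_n$ converge to $F$ in distribution.

Consider the maps whose distance in $\|\cdot\|_{\B_2}$ from every holomorphic map with infinitely many zeros in $\overline{\B}_1$ is at least $\delta^B$. They form a closed set. For a fixed small $\delta$ and all large $n$, it contains $F_n$ with probability at least $1-\delta^q$, so the same is true for $F$. Letting $\delta\to0$ and varying the ball, we see that the zeros of $F$ are almost surely isolated.

By the Skorokhod representation theorem, we may assume that $\tilde F_n\to F$ locally uniformly almost surely. Rouch\'e's theorem in small balls about the zeros of $F$ gives $\tau_{\tilde F_n}\to\tau_F$. This proves (i).

In the real case, $F(x)$ is a nondegenerate Gaussian vector in $\R^d$ for each real $x\in\Omega$. Hence the real zeros of $F$ are almost surely simple \cite[Proposition 6.5]{AW}. A small ball about such a zero contains exactly one zero of $\tilde F_n$ for large $n$, and this zero is real by symmetry. Thus $\tau^{\R}_{\tilde F_n}\to\tau^{\R}_F$. By the Kac--Rice formula \cite[Theorem 6.2]{AW}, $F$ almost surely has no zeros in a given null subset of $\R^d$. Therefore $\tau^{\R}_{\tilde F_n}(S)\to\tau^{\R}_F(S)$ almost surely for the sets $S$ in (ii), and \eqref{2.2} follows from \eqref{2.1}.
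\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.3}]
We have $\E[P_i(X)\overline{P_i(Y)}]=(X\cdot\overline Y)^{n_i}$. Thus the $i$-th component of $F_n$ has covariance
\[
(1+u\cdot\bar v/n)^{n_i}\longrightarrow e^{t_iu\cdot\bar v}.
\]
The second kernel in Assumption 2 vanishes in the complex case, and is obtained by replacing $\bar v$ with $v$ in the real case. The matrices $Q_m$ of the limit are positive definite, because the jets of the monomials span all jets at every point.

For $X\in\C^{d+1}\setminus\{0\}$, put $\pi_k=|X_k|^2/|X|^2$ and $\sigma(X)=\sqrt{n(1-\max_k\pi_k)}$. Note that $\sigma(X)/\sqrt n$ is the distance from $X/|X|$ to the union of the coordinate axes. The multinomial probability $\binom{n_i}{\alpha}\pi^\alpha$ is at most the probability that a binomial variable with parameters $(n_i,\pi_k)$ equals $\alpha_k$. The latter is at most $C(n_i\pi_k(1-\pi_k))^{-1/2}$, which we use for the largest $\pi_k\ge1/(d+1)$. Using also Hoeffding's inequality for $k=0$, we obtain
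\begin{align} \label{4.5}
\binom{n_i}{\alpha}\frac{|X^\alpha|^2}{|X|^{2n_i}}\le\min\left(\frac{C}{\sigma(X)},\ e^{-2n_i(\alpha_0/n_i-\pi_0)^2}\right).
\end{align}
On any fixed ball, $|X_x(u)|^{2n_i}$ is bounded and $\sigma(X_x(u))\ge c\sqrt n$ for large $n$. Hence Assumption 3 holds there with $\delta_n=Cn^{-1/4}$, by \eqref{4.5} and B\'ezout's inequality. Now apply Theorem \ref{thm2.2}.
\end{proof}

\subsection{Proofs for Section 3}

We use the following case of the Kac--Rice formula several times. Let $g_1,\ldots,g_d$ be independent smooth stationary centered Gaussian fields on $\R^d$ with variance one, and suppose that $\nabla g_i(0)$ has covariance $t_i\operatorname{diag}(b_1^2,\ldots,b_d^2)$, where $t_i,b_k>0$. Then the expected number of their common zeros per unit volume is
\begin{align} \label{4.6}
\gamma_d\,\sqrt{t_1\cdots t_d}\ b_1\cdots b_d.
\end{align}
Indeed, the expected absolute determinant of a $d\times d$ matrix with independent standard Gaussian entries is $(2\pi)^{d/2}\gamma_d$.

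\begin{proof}[Proof of Theorems \ref{thm3.1} and \ref{thm3.3}]
We prove both theorems together, setting $r=1$ and $n_1=n$ for critical points. Let $N$ be the number of isolated solutions, or of isolated critical points, on $\Sp^d$. Put $\varrho=\gamma_d\sqrt{t_1\cdots t_d}$ in the first case, and $\varrho=(2\pi)^{-d/2}\E[|\det H|]$ in the second. Call an event \emph{negligible} if its probability is $O(n^{-q})$ for every $q$. We will show that the event
\begin{align} \label{4.7}
\left|n^{-d/2}N-\varrho\vol(\Sp^d)\right|>\eps
\end{align}
is negligible, as is the existence of a non-isolated solution on $\Sp^d$. This gives \eqref{3.1}, since $N=2N_n$ for systems, and its analog for critical points. Almost sure convergence then follows from the Borel--Cantelli lemma, and $L^p$ convergence from the B\'ezout bound $N\le Cn^d$.

For $x\in\Sp^d$, take a real basis in \eqref{2.3} and define $g_x$ by
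\[
g_{x,i}(u)=P_i(X_x(u))\,(1+u\cdot u/n)^{-n_i/2},\qquad|u|<\sqrt n.
\]
This is $P_i$ in a holomorphic chart of the quadric $X\cdot X=1$. The equation $\cD g_x=0$ is equivalent to a polynomial system of degrees $O(n)$, so it has $O(n^d)$ isolated solutions. Let $N_x$ be the number of its isolated real solutions in $\B_1$. These correspond to the points counted by $N$ in the open cap of radius $\arctan n^{-1/2}$ about $x$. Let $\nu$ be the uniform probability measure on $\Sp^d$, and let $v_d$ be the volume of the unit ball of $\R^d$. By Fubini's theorem,
\begin{align} \label{4.8}
\int_{\Sp^d}N_x\,d\nu(x)=a_nN,\qquad a_n=(1+o(1))\frac{v_d\,n^{-d/2}}{\vol(\Sp^d)},
\end{align}
where $a_n$ is the measure of a cap. Set
\[
T=n^{1/10},\qquad G_n=\{x\in\Sp^d:\sigma(x)\ge T\},\qquad\Lambda=e^{\log^2n}.
\]
Let $\cE$ be the event that all coefficients lie in $[-\Lambda,\Lambda]$. Its complement is negligible by Chebyshev's inequality.

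\emph{Step 1: the local limit on $G_n$.} The covariance of $g_{x,i}$ does not depend on $x$, and tends to $\exp(-t_i(u-\bar v)\cdot(u-\bar v)/2)$. The limit field is that of Corollary \ref{cor2.3} multiplied by $e^{-t_iu\cdot u/2}$, so its jets are nondegenerate. For systems, its real zeros have density $\varrho$ by \eqref{4.6}. For $r=1$, its gradient at a real point is a standard Gaussian vector independent of the Hessian, and the Hessian has the law of $H$. So the Kac--Rice formula again gives the density $\varrho$.

If $x\in G_n$ and $u\in\B_4$, then $\sigma(X_x(u))\ge T-8$. By \eqref{4.5}, the basis functions of $g_x$ are bounded by $\delta_n=CT^{-1/2}$ on $\B_4$. Thus Assumptions 1--3 hold along every sequence $x_n\in G_n$. Covering $G_n$ by $O(n^{d/2})$ caps and using Theorem \ref{thm2.1}, we also see that the existence of a non-isolated solution in $G_n$ is negligible.

\emph{Step 2: concentration on $G_n$.} Let
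\[
I_x=\{(i,\alpha):\ |\alpha_0/n_i-x_0^2|\le n^{-1/3}\}.
\]
For $X=X_x(u)$ with $u\in\B_4$ we have $\pi_0=x_0^2+O(n^{-1/2})$. By \eqref{4.5}, the basis functions with indices outside $I_x$ are bounded by $C\exp(-cn^{1/3})$ on $\B_4$. Let $N_x^+$ and $N_x^-$ be the maximum and the minimum of $N_x$ when the coefficients indexed by $I_x$ keep their values and all other coefficients range over $[-\Lambda,\Lambda]$. These are semialgebraic functions of $x$ and the coefficients, and the extremal coefficients can be selected measurably. On $\cE$ we have $N_x^-\le N_x\le N_x^+$, and the extremal maps differ from $\cD g_x$ on $\B_2$ by at most $Cn^d\Lambda\exp(-cn^{1/3})$. Theorem \ref{thm2.2}\,(iii), applied on $\B_2$ along arbitrary sequences $x_n\in G_n$, gives
\[
\sup_{x\in G_n}\left|\E[N_x^\pm]-\varrho v_d\right|\to0\qquad\mbox{and}\qquad\sup_{x\in G_n}\E\left[(N_x^\pm)^p\right]\le C_p.
\]
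Since $\nu(G_n)\to1$, the variables $Y^\pm=\int_{G_n}N_x^\pm\,d\nu(x)$ satisfy $\E[Y^\pm]\to\varrho v_d$.

Call $x$ and $y$ neighbors if $|x_0^2-y_0^2|\le2n^{-1/3}$. Otherwise $I_x$ and $I_y$ are disjoint. Under $\nu$, the density of $y_0^2$ at $s$ is at most $C(s(1-s))^{-1/2}$, so the neighbors of any point have measure $O(n^{-1/6})$. For an integer $p$, write the central moment of $Y^\pm$ of order $2p$ as an integral over $2p$ points. As $N_x^\pm$ depends only on the coefficients indexed by $I_x$, the integrand vanishes unless each point has a neighbor among the others. In that case the neighbor graph contains a forest with at least $p$ edges. Hence
\[
\E\left[(Y^\pm-\E[Y^\pm])^{2p}\right]\le C_p\,n^{-p/6}.
\]
It follows that the event $|\int_{G_n}N_x\,d\nu-\varrho v_d|>\eps$ is negligible for every $\eps>0$.

\emph{Step 3: the coordinate axes.} Let $x$ be one of the $2d+2$ points of $\Sp^d$ on the axes, and use the remaining coordinate vectors in \eqref{2.3}. The central limit theorem fails near $u=0$, so we construct barriers along the complex sphere $|u|=3T$. For $a\in\C^d$ with $|a|=3T$, define
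\[
\hat g_i(u)=P_i(X_x(a+u))\exp\left(-\frac{n_i}{n}\Big(\bar a\cdot u+\frac{|a|^2}{2}\Big)\right),\qquad u\in\B_4.
\]
Then
\[
\E\left[\hat g_i(u)\overline{\hat g_i(v)}\right]=\exp\left(\frac{n_i}{n}\,u\cdot\bar v+O(T^4/n)\right).
\]
Thus for every $m$ there is $\lambda>0$ such that $\hat g$ is $(m,\lambda)$-regular for large $n$, uniformly in $a$. Since $\sigma(X_x(a+u))\ge T$, its basis functions are bounded by $\delta=CT^{-1/2}$. Moreover, $g_x(a+u)=e^{h(u)}\hat g(u)$ with a nonrandom $h$ such that $\|h\|_{\B_4}\le CT^2\le\delta^{-5}$.

Cover the sphere $|u|=3T$ by $O(T^{2d})$ unit balls centered on it, and apply Lemma \ref{lem4.5} with any $q\ge5$. Outside an event of probability $O(T^{2d-q/2})$, the map $\cD g_x$ has an $e^{-CT^2}$-barrier at every point of this sphere. Then each component of $\{|\cD g_x|<e^{-CT^2}\}$ that meets $\overline{\B}_{3T}$ lies in $\B_{4T}$. On $\cE$ we have $\|g_x\|_{\B_{6T}}\le e^{CT^2}$, and hence $\|\cD g_x\|_{\B_{5T}}\le e^{CT^2}$. By Lemma \ref{lem4.1}, the zeros of $\cD g_x$ in $\overline{\B}_{3T}$ are isolated, and their number is $O(T^{2d})=O(n^{d/5})$.

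All caps centered outside $G_n$ lie in these $2d+2$ regions. So $\int_{\Sp^d\setminus G_n}N_x\,d\nu=O(a_nn^{d/5})=o(1)$ outside the exceptional events. As $q$ is arbitrary, Step 2 and \eqref{4.8} show that \eqref{4.7} is negligible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3.2}]
Complete $P_1,\ldots,P_k$ to a system \eqref{1.1} by $d-k$ independent Gaussian elliptic polynomials of degree $n$. Almost surely, they cut the $(d-k)$-dimensional components of $\{P_1=\cdots=P_k=0\}$ in a finite set. Components of larger dimension contain no isolated solutions. Hence $N_n$ is almost surely the number of solutions in the semialgebraic set whose volume is $V_n$. The embedding $x\mapsto(\binom n\alpha^{1/2}x^\alpha)_{|\alpha|=n}$ of $\RP^d$ multiplies lengths by $\sqrt n$, and turns the Gaussian equations into a uniformly distributed projective subspace. Crofton's formula gives
\[
\frac{V_n}{\sqrt{n_1\cdots n_k}\,\vol(\RP^{d-k})}=\E\left[Z_n\mid P_1,\ldots,P_k\right],\qquad Z_n=\frac{N_n}{\sqrt{n_1\cdots n_d}}.
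\]
Convergence in $L^p$ follows from Theorem \ref{thm3.1}. By \eqref{3.1} and $Z_n\le Cn^{d/2}$, the series $\sum_n\E[(|Z_n-1|-\eps)_+]$ converges for every $\eps>0$. Therefore the conditional expectations also tend to $1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.4}]
Let $P=(P_1,\ldots,P_d)$. For $a$ in the closed unit polydisk, put
\[
s_k=\max(1-|a_k|,1/n),\qquad z_k(u)=a_k+s_ku_k/8,\qquad g_a(u)=(s_1\cdots s_d)^{1/2}P(z(u)).
\]
We call $z(\overline{\B}_1)$ the \emph{cell} at $a$. The first three steps show that each cell contains a bounded expected number of isolated solutions.

\emph{Step 1: regularity.} For $u\in\B_4$ we have $\sum_{j\le n}|z_k|^{2j}\le C/s_k$ and $\max_{j\le n}|z_k|^j\le C$. Thus $\E[|g_a|^2]\le C$ on $\B_4$, and the basis functions of $g_a$ are bounded by $C(\min_ks_k)^{1/2}$.

We claim that for every $m$ there is $\lambda>0$ such that all $g_a$ are $(m,\lambda)$-regular for large $n$. Discarding terms decreases $Q_m$, so we keep only those with $\alpha_k\le n/d$ for all $k$. The covariance matrix of the derivatives $\partial^\beta g_{a,i}$, $\beta\in\{0,\ldots,m\}^d$, is then the tensor product of the matrices
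\[
\Big(s\sum_{j\le n/d}(s/8)^{l+l'}(z^j)^{(l)}\,\overline{(z^j)^{(l')}}\Big)_{l,l'=0}^m,\qquad s=s_k,\ z=z_k(u).
\]
Suppose that the least eigenvalue of such a matrix tends to zero along a sequence with $n\to\infty$. If $s$ stays bounded below, the terms $j\le m$ give a contradiction, since $((z^j)^{(l)})_{j,l\le m}$ is triangular with diagonal entries $l!$ and bounded entries. So we may assume that $s\to0$. A rotation of $z$ does not change the eigenvalues, so let $z>0$. Then $|1-z|\le2s$, and we may assume that $(1-z)/s\to b$. The terms $j\le1/(ds)$ form Riemann sums converging to the positive definite matrix
\[
\Big(8^{-l-l'}\int_0^{1/d}t^{l+l'}e^{-2bt}\,dt\Big)_{l,l'=0}^m.
\]
This is again a contradiction, and the claim is proved.

\emph{Step 2: a rough bound.} For $T\ge2$, let $M_T$ be the number of isolated complex solutions in $\Delta_T=\{\max_k|z_k|\le1-1/T\}$. Suppose that $T_0\le T\le n$, where $T_0$ is a large constant. The boundary of $\Delta_T$ is covered by $O(T^{2d})$ cells centered on it, each with $\min_ks_k=1/T$. Apply Lemma \ref{lem4.5} in these cells with $h=0$, $\delta=CT^{-1/2}$ and $q=16d$. Since $|P(z(u))|\ge|g_a(u)|$, we find that, outside an event of probability $O(T^{-6d})$, each component of $\{|P|<T^{-B}\}$ that meets $\partial\Delta_T$ lies in one of the sets $z(\B_2)$. Hence all components that meet $\Delta_T$ lie in the open polydisk of radius $1-3/(4T)$.

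Let $U$ be the polydisk of radius $1-1/(2T)$. Then $\E[\|P\|_U]\le d(2T)^d$, so $\|P\|_U\le T^{7d}$ outside an event of probability $O(T^{-6d})$. Lemma \ref{lem4.1} with $\theta=1-1/(4T)$ gives $M_T\le(CT\log T)^d$ off the two events. Thus
\[
\P(M_T>T^{2d})\le T^{-5d},\qquad T\ge T_0,
\]
the case $T>n$ being trivial by B\'ezout's inequality. Since $M_T$ increases with $T$, we have $\P(M_T>t^{2d})\le t^{-5d}$ for all $t\ge\max(T,T_0)$. Therefore $\E[M_T^2]\le CT^{4d}$ for all $T\ge2$ and all $n$.

\emph{Step 3: the bound in a cell.} Let $Z_a$ be the number of isolated solutions in the cell at $a$, and let $T=1/\min_ks_k\le n$. If $2T\le n$, then the cell lies in $\Delta_{2T}$. Otherwise $Z_a\le n^d\le(2T)^d$. In both cases $\E[Z_a^2]\le CT^{4d}$. If $T$ is larger than a suitable constant, we use Theorem \ref{thm2.1} and \eqref{4.4} with $p=1$, $q=8d$ and $\delta_0=CT^{-1/2}$. For bounded $T$ the preceding estimate suffices. We conclude that
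\begin{align} \label{4.9}
\E[Z_a]\le C\quad\mbox{for all }a\mbox{ and }n.
\end{align}

\emph{Step 4: the main term.} Fix $\eps\in(0,1/4)$, and consider $t\in\Z^d$ with
\begin{align} \label{4.10}
\eps\log n\le\max_k|t_k|\le(1/2-\eps)\log n.
\end{align}
On $\Omega=\{u:\ |\Re u_k|<2,\ |\Im u_k|<1/2\mbox{ for all }k\}$, define
\[
g_n(u)=\frac{P(\tanh(t_1+u_1),\ldots,\tanh(t_d+u_d))}{\cosh(t_1+u_1)\cdots\cosh(t_d+u_d)}.
\]
The change of variables is injective on $\Omega$. Both $1-|\tanh(t_k+u_k)|^2$ and $|\cosh(t_k+u_k)|^{-2}$ are comparable to $e^{-2|t_k|}$. Hence the basis functions of $g_n$ are bounded by $Cn^{-\eps}$, and $|\tanh(t_k+u_k)|\le1-cn^{2\eps-1}$. Summing geometric series, we see that the covariance of each component tends to
\[
\prod_{k=1}^d\frac{1}{\cosh(u_k-\bar v_k)},
\]
uniformly in $t$. The limit field is given by the same formula as $g_n$, with $t=0$ and an infinite Gaussian power series in place of $P$. Its jets are therefore nondegenerate. By Theorem \ref{thm2.2} and \eqref{4.6}, the image of $t+[0,1)^d$ under the coordinatewise map $\tanh$ contains $\gamma_d+o(1)$ isolated solutions on average, uniformly in $t$. There are $(1+O(\eps))\log^dn$ points $t$ satisfying \eqref{4.10}.

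Every remaining point $x\in[-1,1]^d$ has a coordinate with $1-|x_k|\ge cn^{-2\eps}$ or $1-|x_k|\le Cn^{2\eps-1}$. The interval $[-1,1]$ is covered by $O(\log n)$ intervals of the form $|x-a|\le\max(1-|a|,1/n)/(8\sqrt d)$, and the two ranges just named by $O(\eps\log n)$ of them. A product of such intervals lies in a cell. By \eqref{4.9}, the set of points with such a coordinate contributes $O(\eps\log^dn)$ to the expectation. This set includes all points with a coordinate equal to $0$ or $\pm1$. Letting $\eps\to0$, we find that each of the sets $[-1,1]^d$ and $\{0<|x_k|<1\mbox{ for all }k\}$ contains $(\gamma_d+o(1))\log^dn$ isolated solutions on average.

Finally, homogenize the system. The space $\RP^d$ is the union of the $d+1$ cubes $\{|X_k|\le|X_l|\mbox{ for all }k\}$, $l=0,\ldots,d$, whose interiors are disjoint. In the chart $X_l=1$ we again have a Kac system. The estimate for the first set gives the upper bound in the theorem, and the estimate for the second gives the lower bound.
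\end{proof}

For the last proof, let $\omega$ be the density of $\mu_E$, which is positive and continuous in the interior of $E$, and let $K_n(x,y)=\sum_{k=0}^np_k(x)p_k(y)$. Since $w>0$ almost everywhere on $E$, the measure $w\,dx$ is regular in the sense of Stahl and Totik \cite[Theorem 4.1.1]{ST}. We can therefore use the following result of Simon \cite{Si} and Totik \cite{To}.

\medskip
\noindent\textbf{Sine Kernel Theorem} \textit{Uniformly for $x$ in compact subsets of $E_0$ and $u,v$ in compact subsets of $\R$,}
\begin{align} \label{4.11}
\lim_{n\to\infty}\frac{w(x)}{n\,\omega(x)}\,K_n\left(x+\frac un,x+\frac vn\right)=\frac{\sin\pi\omega(x)(u-v)}{\pi\omega(x)(u-v)}.
\end{align}

\begin{proof}[Proof of Theorem \ref{thm3.5}]
Let $J\subset E_0$ be a compact interval, and let $x$ range over a compact subset of its interior. The Bernstein--Walsh inequality gives $|p(x+u/n)|\le e^{C|u|}\|p\|_J$ for $u\in\C$ and polynomials $p$ of degree at most $n$. Applying it to $p=\sum_{k\le n}c_kp_k$ with $\sum|c_k|^2=1$, we get $\sum_{k\le n}|p_k(x+u/n)|^2\le Cne^{C|u|}$. By Vitali's theorem, \eqref{4.11} also holds for $u,v$ in compact subsets of $\C$.

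For $x$ in a compact subset of $E_0^d$, write $\omega_k=\omega(x_k)$ and
\[
g_n(u)=P(x+u/n)\prod_{k=1}^d\left(\frac{w(x_k)}{n\omega_k}\right)^{1/2}.
\]
By \eqref{3.2} and the Bernstein--Walsh inequality, the basis functions of $g_n$ are $O(n^{-c})$ on each fixed ball. By the multihomogeneous B\'ezout inequality \cite{Fu},
\begin{align} \label{4.12}
\tau_P(\C^d)\le d!\,n^d.
\end{align}
The limit $g$ has independent stationary components, whose spectral measure is uniform on $\Pi=\prod_k[-\pi\omega_k,\pi\omega_k]$. Its jets are nondegenerate, because no nonzero polynomial vanishes on $\Pi$. Thus Theorem \ref{thm2.2} applies on every ball, along every convergent sequence of points $x$. By \eqref{4.6} with $b_k=\pi\omega_k/\sqrt3$,
\[
\E\left[N_n\big(x+[0,1/n]^d\big)\right]\longrightarrow\gamma_d(\pi/\sqrt3)^d\,\omega_1\cdots\omega_d
\]
locally uniformly in $x\in E_0^d$. Integrating over slightly smaller and slightly larger boxes, we obtain \eqref{3.3} for every compact box $S\subset E_0^d$.

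To control the other real solutions, we show that the complex solutions lying over such boxes nearly exhaust \eqref{4.12}. Let $U(u)=\E[\log|g_1(u)|]$, where $g_1$ now denotes the first component of $g$, and let $dd^c=(i/\pi)\partial\bar\partial$. A centered complex valued Gaussian variable $\xi$ with $\E[|\xi|^2]=1$ satisfies $\E[|\log|\xi||]\le C$. Hence $U$ is a locally bounded plurisubharmonic function, and
\[
U(u)=\frac12\log\E\left[|g_1(u)|^2\right]+O(1)=\pi\sum_k\omega_k|y_k|+o(|y|)\quad\mbox{as }y=\Im u\to\infty.
\]
By stationarity $U$ depends only on $y$, so it is a convex function of $y$. The components of $g$ are independent, and each vanishes at a given point with probability zero. Their zero sets thus intersect properly almost surely. As in \cite{SZ}, applying the Poincar\'e--Lelong formula and Fubini's theorem to one component at a time gives
\[
\E[\tau_g]=(dd^cU)^d.
\]
The right-hand side equals $d!\,(2\pi)^{-d}$ times the product of Lebesgue measure in $\Re u$ and the real Monge--Amp\`ere measure of $U$ in $y$. The subgradients of $U$ cover the interior of $\Pi$, so the latter measure has mass at least $(2\pi)^d\omega_1\cdots\omega_d$. Theorem \ref{thm2.2} and lower semicontinuity on open sets now give
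\[
\liminf_{n\to\infty}\E\left[\tau_P\big(x+(0,1/n)^d+i\R^d\big)\right]\ge d!\,\omega_1\cdots\omega_d.
\]
Given $\eps>0$, choose a finite disjoint union $S_\eps$ of compact boxes in $E_0^d$ with $\mu_E^{\otimes d}(S_\eps)>1-\eps$. Integration in $x$ and Fatou's lemma yield
\[
\liminf_{n\to\infty}n^{-d}\,\E\left[\tau_P(S_\eps+i\R^d)\right]\ge d!\,(1-\eps).
\]
By \eqref{4.12}, $\limsup_{n\to\infty}n^{-d}\,\E[N_n(\R^d\setminus S_\eps)]\le d!\,\eps$. Letting $\eps\to0$ proves \eqref{3.3} for every product of intervals.
\end{proof}

\end{document}
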